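\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\M}{{\overline{\mathcal M}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\td}{{\rm td}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Aut}{{\rm Aut}\,}
\newcommand{\la}{\langle\!\langle}
\newcommand{\ra}{\rangle\!\rangle}
\newcommand{\stmt}[2]{\medskip\noindent{\sc #1} #2: }
\newcommand{\pf}{\medskip\noindent{\it Proof}: }
\begin{document}

\title[$K$-theoretic topological gravity]{$K$-theoretic topological gravity and holomorphic forms on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We determine the large genus asymptotics of the correlators of two-dimensional topological gravity in $K$-theory. In particular, the arithmetic genus of the moduli space $\M_g$ of stable curves grows factorially. Hence $\M_g$ carries nonzero holomorphic forms of positive degree for every large $g$, and the Chow group of zero-cycles on $\M_{g,n}$ has infinite rank for all but finitely many $(g,n)$ with $g\geq 1$.\end{abstract}

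\maketitle

\section*{Introduction}

When two-dimensional topological gravity is formulated in $K$-theory, its correlators are the holomorphic Euler characteristics of products of cotangent lines on the stacks $\M_{g,n}$ of stable curves. We find the asymptotics of these integers as $g\to\infty$ (Theorem 2.5). The simplest case is
$$\chi(\M_g,\cO)\;\sim\;(-1)^{g-1}\,c\;\Gamma\Bigl(2g-\frac52\Bigr)\Bigl(\frac{5}{36}\Bigr)^{2g-5/2},$$
where $c$ is an explicit positive constant. This is a holomorphic counterpart of the growth of the topological Euler characteristic discovered by Harer and Zagier \cite{HZ}. It shows that $\M_g$ has holomorphic forms of positive degree, in very large numbers, for all large $g$. It follows that the Chow group of zero-cycles on $\M_{g,n}$ has infinite rank for all but finitely many $(g,n)$ with $g\geq1$, as Pandharipande and Schmitt speculated \cite{PS}. The forms found before on these spaces come from cusp forms and require many marked points; see \cite{FP,PS}. We know of no earlier proof that any $\M_g$ has one.

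The argument starts from Kawasaki's Riemann--Roch formula, recalled in \S1 with the other background. The untwisted term of this formula is a sum over graphs of Kontsevich--Witten correlators at one point of the large phase space (\S2.1). These correlators are nonnegative, and their asymptotics can be found exactly (\S2.2). Graphs with more than one vertex are then negligible (\S2.3), and so are the terms coming from automorphisms of curves (\S2.4). The remaining graphs sum to an exponential, which cannot vanish (\S2.5). The geometric consequences are drawn in \S2.6, and two appendices prove the estimates stated in \S\S2.2 and 2.4. The method does not identify the degrees of the forms, and we give no explicit lower bound for $g$.

Morava \cite{Mor} proposed that topological gravity should be understood through generalized cohomology. He expressed its coupling constant by the cobordism classes of the spaces $\M_{0,n}$, and suggested $K$-theory as the natural home of the invariants. Such theories have since been constructed \cite{Lee04,CG,AMS,AB}, but their values in high genus have remained obscure even when the target is a point. In $K$-theory there are formulas in genus zero \cite{Lee97} and genus one \cite{LQ}. Givental, following his work with Tonita \cite{GT}, has organized the terms of Kawasaki's formula in every genus as a sum over graphs \cite{Giv}, and we sort the twisted sectors in a similar way.

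The closest earlier work is in physics. Eberhardt \cite{Eb} applied the index theorem on $\M_{g,n}$ to chiral three-dimensional gravity. The integrals of \S2.2 are a special case of the `quantum volumes' of Collier, Eberhardt, M\"uhlmann and Rodriguez \cite{CEMR}, who predicted the growth of these volumes from a matrix model. The first half of Appendix I adapts the method that Mirzakhani and Zograf \cite{Mir,MZ} developed for Weil--Petersson volumes.

\section{Conventions and preliminaries}

\subsection{} We work over the complex numbers. The cotangent line at the $i$th marked point is $L_i$, with $\psi_i=c_1(L_i)$; the $\kappa_k$ are the classes of Arbarello and Cornalba; and $\Omega$ is the cotangent bundle of $\M_{g,n}$. We call
$$\ell=2g-2+n>0$$
the {\it size} of $(g,n)$. Sizes add when curves are glued. Both $g$ and $n$ are at most $\ell+2$, and $\dim\M_{g,n}\leq2\ell$.

The letter $C$ denotes a positive constant, independent of the genus, whose value may change at each appearance. We write $a\asymp b$ if $C^{-1}b\leq a\leq Cb$. A power series is {\it majorized} by another if its coefficients are bounded in absolute value by those of the other. Two elementary facts will be used often. If $a$ is an integer between $0$ and a fixed multiple of $\ell$, then
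\begin{equation}\label{fact} C^{-\ell}\ell^a\leq a!\leq C^\ell\ell^a .\end{equation}
If $\zeta\neq1$, $\zeta^m=1$ and $|u|\leq 1/m$, then
\begin{equation}\label{root} |1-\zeta|\geq 4/m,\qquad |e^u-1|\leq 2/m,\qquad |1-\zeta e^u|\geq 2/m .\end{equation}

\subsection{} For a series $\sigma(z)=\sum_{k\geq1}\sigma_kz^k$ put $\kappa(\sigma)=\exp\sum\sigma_k\kappa_k$ and
$$\la\tau_{d_1}\cdots\tau_{d_n}\ra_g=\int_{\M_{g,n}}\kappa(\sigma)\,\psi_1^{d_1}\cdots\psi_n^{d_n}.$$
Write $ze^{-\sigma(z)}=\sum_{k\geq1}c_kz^k$. These numbers are the partial derivatives of the Kontsevich--Witten potential at the point $t_0=t_1=0$, $t_k=-c_k$ for $k\geq2$ \cite{MaZ}. They therefore satisfy the dilaton, KdV and Virasoro equations \cite{Wit,Kon,DVV}.

\stmt{Lemma}{1.2} {\it Let $T\geq1$ and $\sigma_k=k!\,T^k$. Then
$$\int_{\M_{g,n}}\kappa(\sigma)\prod_{i=1}^n\Bigl(\sum_{k\geq0}k!\,T^k\psi_i^k\Bigr)\leq (CT^2)^\ell\,\ell!\,,$$
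with $C$ an absolute constant.}

\pf Aggarwal \cite[Proposition 1.2]{Agg} shows that
$$\prod(2d_i+1)!!\int_{\M_{g,n}}\prod\psi_i^{d_i}\leq\Bigl(\frac32\Bigr)^{n-1}\frac{(6g+2n-5)!!}{24^g\,g!},$$
and the right side is at most $C^\ell\ell!$. Monomials in the $\kappa$ and $\psi$ classes have nonnegative integrals, because these are intersection numbers of nef classes on fiber powers of the universal curve. The pushforward of $\psi_{n+1}^{k_1+1}\cdots\psi_{n+j}^{k_j+1}$ from $\M_{g,n+j}$ is $\kappa_{k_1}\cdots\kappa_{k_j}$ plus other monomials. So a term of our integral with $j$ ordered $\kappa$-factors is at most $T^{2\ell}C^{\ell+j}(\ell+j)!/j!$. Here $j\leq2\ell$, and there are at most $C^\ell$ terms. \qed

\subsection{} Let $H$ be a smooth Deligne--Mumford stack with a normal crossing divisor. Let $H^{(j)}$ be the stack of points of $H$ together with $j$ distinct ordered branches of the divisor, and $\nu^{(j)}:H^{(j)}\to H$ the projection. Write $\nu=\nu^{(1)}$, and let $x$ be the Chern class of its normal bundle. For a class $\varphi$ on $H^{(1)}$, the self-intersection formula gives
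\begin{equation}\label{expo}\exp(\nu_*\varphi)=\sum_{j\geq0}\frac1{j!}\,\nu^{(j)}_*\prod_{i=1}^j\frac{e^{x_i\varphi_i}-1}{x_i}.\end{equation}
For the boundary of $\M_{g,n}$ this is a sum over stable graphs $G$, with weights $1/|\Aut G|$, of pushforwards along the glueing maps $\xi_G$. At an edge, $x=-\psi-\psi'$.

Stable graphs can be counted by labelling their vertices and half-edges. Consider those with $N$ vertices and $E$ edges, where the vertex $v$ has genus $g_v$, carries $n_v$ legs, and meets $a_v$ halves of edges. A nonnegative function of these data, summed over graphs with weights $1/|\Aut G|$, is at most its sum over ordered lists $(g_v,n_v,a_v)_{v=1}^N$ with weights
\begin{equation}\label{count}\frac{n!\,(2E-1)!!}{N!\,\prod n_v!\,a_v!}.\end{equation}
For example, if $\ell_v$ is the size of $v$, then
\begin{equation}\label{crude}\sum_G\frac1{|\Aut G|}\prod_v\ell_v!\leq C^\ell\ell!\end{equation}
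with $C$ absolute. Indeed there are at most $C^\ell$ lists, and $\ell_v!\leq C^{\ell_v}(2g_v)!\,n_v!\,a_v!$. By (\ref{fact}) each list contributes at most $C^\ell$ times $\ell$ to the power $n+E-N+2\sum g_v\leq\ell+1$.

\subsection{} A point of the inertia stack $I\M_{g,n}$ is a stable pointed curve $X$ with an automorphism $h$. Bundles on this stack split into eigenbundles for $h$. Let $\cK$ be the multiplicative class which assigns to a Chern root $x$ with eigenvalue $\zeta$ the factor
$$\frac{x}{e^x-1}\quad\text{if }\zeta=1,\qquad\frac1{1-\zeta e^x}\quad\text{if }\zeta\neq1.$$
If $\zeta_i$ is the eigenvalue of $h$ on $L_i$, Kawasaki's formula \cite{Kaw,To} reads
\begin{equation}\label{kaw}\chi\Bigl(\M_{g,n},\bigotimes L_i^{d_i}\Bigr)=\int_{I\M_{g,n}}\cK(\Omega)\prod_i\zeta_i^{d_i}e^{d_i\psi_i}.\end{equation}
On the component $h=1$, the class $\cK(\Omega)$ is obtained from $\td(\Omega)$ by changing the sign of the terms of odd complex degree.

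\section{The large genus limit}

\subsection{} For the rest of this section let
$$\sigma(z)=\frac{13z}{24}+\log\frac{z/2}{\sinh(z/2)},\qquad P(z)=\frac1z-\frac{e^{-z/24}}{1-e^{-z}}.$$
Then $ze^{-\sigma(z)}=e^{-z/24}-e^{-25z/24}$. In terms of Bernoulli polynomials, $P(z)=-\sum_{k\geq1}B_k(23/24)z^{k-1}/k!$.

\stmt{Proposition}{2.1} {\it On $\M_{g,n}$,}
$$\td(\Omega)=\sum_G\frac1{|\Aut G|}\,\xi_{G*}\Bigl(\prod_{\rm vertices}\kappa(\sigma)\prod_{\rm edges}P(\psi+\psi')\prod_{\rm legs}e^{-\psi_i/24}\Bigr).$$

\pf The residue sequence gives $\Omega=\Omega^{\log}-\nu_*\cO$ in $K$-theory, where $\Omega^{\log}$ is the direct image of $\omega^2(\sum p_i)$ from the universal curve. By Grothendieck--Riemann--Roch \cite{Chi},
$$(k+1)!\,\ch_k\Omega^{\log}=B_{k+1}(2)\kappa_k-B_{k+1}(1)\sum\psi_i^k+B_{k+1}(0)\,\nu_*\!\!\sum_{a+b=k-1}\!\!(-\psi)^a\psi'^b$$
for $k\geq1$. Thus $\ch_1\Omega^{\log}=(13\kappa_1-\sum\psi_i+\nu_*1)/12$, and $\ch_k\Omega^{\log}=\kappa_k/k!$ for even $k>0$. No other terms matter, since the logarithm of the Todd series is $x/2$ plus the even function $\log((x/2)/\sinh(x/2))$. Also $\ch(\nu_*\cO)=\nu_*((1-e^{-x})/x)$. Therefore
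$$\td(\Omega)=\kappa(\sigma)\,e^{-\sum\psi_i/24}\exp(\nu_*\varphi),\qquad x\varphi=\frac x{24}+\log\frac x{e^x-1}.$$
Now apply (\ref{expo}), noting that $(e^{x\varphi}-1)/x=P(-x)$. \qed

\subsection{} Put
$$R=\frac{2\pi}{\sqrt3},\qquad w_k=\frac{R^{2k}}{(2k+1)!!},\qquad f(\ell)=\Gamma\Bigl(\ell-\frac12\Bigr)\Bigl(\frac5{36}\Bigr)^{\ell-1/2}.$$
The vertices in Proposition 2.1 are controlled by the next result, which is proved in Appendix I.

\stmt{Proposition}{2.2} {\it There is an absolute constant $C$ such that
$$0\leq\la\tau_{k_1}\cdots\tau_{k_n}\ra_g\leq C^{n+1}f(\ell)\prod w_{k_i}$$
for all stable $(g,n)$ and all $k_i\geq0$. If $n$ and the $k_i$ are fixed and $g\to\infty$, then}
$$\la\tau_{k_1}\cdots\tau_{k_n}\ra_g\sim(2\pi)^{-5/2}f(\ell)\prod(2Rw_{k_i}).$$

\subsection{} Growth of this kind concentrates a sum over graphs on a single vertex.

\stmt{Lemma}{2.3} {\it Fix $n$ and $B\geq1$. Summing over the stable graphs of type $(g,n)$ with at least two vertices,}
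$$\sum_G\frac1{|\Aut G|}\prod_vB^{a_v+1}f(\ell_v)=O\bigl(\ell^{-1/6}f(\ell)\bigr).$$

\pf We use (\ref{count}). Fix the list of sizes, renumber it so that $\ell_1\geq\dots\geq\ell_N$, and put $\mu=\ell!/\prod\ell_v!$. Then
\begin{equation}\label{mu}\mu=\prod_v\binom{\ell_1+\dots+\ell_v}{\ell_v}\geq\prod_{v=1}^Nv^{\ell_v}.\end{equation}
Since $f(\ell)\asymp\ell!\,\ell^{-3/2}(5/36)^\ell$ and $\ell\leq N\prod\ell_v$, we have $\prod f(\ell_v)\leq C^Nf(\ell)/\mu$.

The genera are determined by the $\ell_v,n_v,a_v$. Summing $n!/\prod n_v!$ over the $n_v$ gives $N^n\leq C^N$. As $a_v\leq\ell_v+2$, we may insert the factors $v^{(\ell_v+2-a_v)/2}\geq1$ and then sum over the $a_v$ without this restriction. This gives
$$\sum_{(a_v)}(2E-1)!!\prod_v\frac{B^{a_v}}{a_v!}\leq N!\prod_vv^{\ell_v/2}\exp\Bigl(\frac12\Bigl(B\sum_vv^{-1/2}\Bigr)^2\Bigr)\leq N!\,\mu^{1/2}e^{2B^2N}.$$
So each ordered list of sizes contributes at most $C^N\mu^{-1/2}f(\ell)$.

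For $N\geq2$ we have $\mu\geq\ell$, and (\ref{mu}) gives $\mu\geq N!$ and $\mu\geq2^{\ell_2+\dots+\ell_N}$. A list is determined by the position of a largest entry and by its other entries. The whole sum is therefore at most
$$\ell^{-1/6}f(\ell)\sum_{N\geq2}\frac{NC^N}{(N!)^{1/6}}\Bigl(\sum_{k\geq1}2^{-k/6}\Bigr)^{N-1},$$
and this series converges. \qed

\subsection{} Call a component $Z$ of $I\M_{g,n}$ {\it moving} if, at its general point $(X,h)$, no irreducible component of $X$ is fixed pointwise by $h$. On a moving component each $\zeta_i$ has order $m_i\geq2$. For $\Lambda\geq1$ put
$$W_{g,n}(\Lambda)=\sum_{Z\ {\rm moving}}\ \sum_{k_1,\dots,k_n\geq0}\Bigl|\int_Z\cK(\Omega)\prod\psi_i^{k_i}\Bigr|\prod_i\Lambda^{m_i}(\Lambda m_i)^{k_i}.$$
Appendix II shows that this grows only like the square root of $\ell!$.

\stmt{Proposition}{2.4} {\it For all stable $(g,n)$ we have $W_{g,n}(\Lambda)\leq C^\ell\ell^{\ell/2}$, where $C$ depends only on $\Lambda$.}

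\subsection{} Define
$$S(d)=4\sqrt3\;\frac{\sin\bigl(\frac\pi3\sqrt{24d+1}\bigr)}{\sqrt{24d+1}},\qquad\varpi=\sum_{k\geq1}\frac{B_k(23/24)}{2k\,(2k)!}\Bigl(\frac{32\pi^2}3\Bigr)^k,$$
and $c=(2\pi)^{-5/2}e^{-\varpi}$. Numerically $\varpi\approx15.65$. For $d\in\Z$ the number $S(d)$ is real, and it is nonzero because $24d+1$ is prime to $3$.

\stmt{Theorem}{2.5} {\it Fix $n\geq0$ and $d_1,\dots,d_n\in\Z$. As $g\to\infty$,}
$$\chi\Bigl(\M_{g,n},\bigotimes L_i^{d_i}\Bigr)\sim(-1)^{g-1+n}\,c\;\Gamma\Bigl(2g+n-\frac52\Bigr)\Bigl(\frac5{36}\Bigr)^{2g+n-5/2}\prod_{i=1}^nS(d_i).$$

\pf We first rewrite (\ref{kaw}) as a sum over colored graphs. Let $(X,h)$ be a general point of a component of $I\M_{g,n}$. Color white the irreducible components of $X$ which are fixed pointwise. They are smooth and disjoint, since a node with two white branches could be smoothed equivariantly. Color black the connected components of the union of the other irreducible components. A black curve is either all of $X$ or meets a white one. So $h$ preserves it and fixes its marked and attaching points, and it is a general point of a moving component.

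At a node joining the two colors, $h$ acts on the conormal line $L\otimes L'$ by some $\zeta\neq1$, and the node cannot be smoothed equivariantly. Thus glueing spaces $\M$ to moving components along a bipartite stable graph $G$ sweeps out whole components of $I\M_{g,n}$, with total degree $|\Aut G|$ over each. Every component arises from exactly one $G$. Under glueing, $\Omega$ becomes in $K$-theory the sum of the cotangent bundles of the factors and the lines $L\otimes L'$.

Now expand each white factor by Proposition 2.1. Then (\ref{kaw}) becomes a sum, with weights $1/|\Aut G|$, over stable graphs with white and black vertices and no edge joining two black ones. Up to signs of monomials, the factors are as follows:
\begin{itemize}
\item a white vertex carries $\kappa(\sigma)$, and its legs carry $e^{-(d_i+1/24)\psi_i}$;
\item a black vertex carries $\cK(\Omega)$ on the moving components, and its legs carry $\zeta_i^{d_i}e^{d_i\psi_i}$;
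\item an edge with two white ends carries $P(\psi+\psi')$;
\item an edge with a white end $\psi$ and a black end $\psi'$ carries $e^{\psi/24}/(1-\zeta e^{\psi+\psi'})$.
\end{itemize}

By Proposition 2.2, a power $\psi^a$ at a white vertex costs a factor $w_a\leq(R^2/2)^a/a!$. So each white leg, and each edge with two white ends, costs a bounded factor. On an edge of the last kind, let $\zeta$ have order $m$. By (\ref{root}) and Cauchy's inequality, the coefficient of $\psi^a\psi'^k$ is at most $m(2m)^{a+k}$ in absolute value. Summing against $w_a$ gives at most $me^{R^2m}(2m)^k$. For a large fixed $\Lambda$, these factors and the black legs are absorbed in $W(\Lambda)$, which is at most $Cf(\ell_v)$ by Proposition 2.4.

Hence a colored graph contributes at most $|\Aut G|^{-1}\prod B^{a_v+1}f(\ell_v)$ in absolute value, for some fixed $B$. Doubling $B$ accounts for the colorings. By Lemma 2.3 the graphs with two or more vertices contribute $o(f(\ell))$. By Proposition 2.4 so does the graph consisting of one black vertex.

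There remain the graphs with one white vertex and $j\geq0$ loops. They give
\begin{equation}\label{loops}(-1)^{3g-3+n}\sum_{j=0}^g\frac1{2^jj!}\int_{\M_{g-j,n+2j}}\kappa(\sigma)\prod_{\rm loops}P(\psi+\psi')\prod_{i=1}^ne^{-(d_i+1/24)\psi_i}.\end{equation}
Every space here has size $\ell$. After division by $f(\ell)$, the first part of Proposition 2.2 lets us pass to the limit monomial by monomial, by dominated convergence. The second part says that in the limit each $\psi^a$ is replaced by $2Rw_a$, and the result is multiplied by $(2\pi)^{-5/2}$. This substitution acts by
$$e^{u\psi}\mapsto\frac{2\sinh(R\sqrt{2u})}{\sqrt{2u}},\qquad\frac12e^{u(\psi+\psi')}\mapsto\frac{\sinh^2(R\sqrt{2u})}u=\sum_{k\geq1}\frac{(8R^2)^ku^{k-1}}{2\,(2k)!}.$$
It therefore sends the $i$th leg to $S(d_i)$, and $\frac12P(\psi+\psi')$ to $-\varpi$. The sum over $j$ in (\ref{loops}) becomes $e^{-\varpi}$, and the theorem follows. \qed\medskip

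Here is a check. We have $S(0)=6$ and $S(1)=-6/5$. Pushing forward from $\M_{g,1}$ to $\M_g$ then gives $\chi(\E^*)\sim\frac53g\,\chi(\cO)$ and $\chi(\E)\sim\frac13g\,\chi(\cO)$ for the Hodge bundle $\E$. The coefficients add up to $2g$, in agreement with Mumford's relation $\ch(\E\oplus\E^*)=2g$.

\subsection{} By Hodge symmetry $\chi(\M_g,\cO)=\sum_p(-1)^p\dim H^0(\M_g,\Omega^p)$. The case $n=0$ of the theorem thus gives

\stmt{Corollary}{2.6} {\it As $g\to\infty$,
$$\sum_{p>0,\ p\,\equiv\,g-1\ ({\rm mod}\ 2)}\dim H^0(\M_g,\Omega^p)\;\geq\;(c+o(1))\,\Gamma\Bigl(2g-\frac52\Bigr)\Bigl(\frac5{36}\Bigr)^{2g-5/2}.$$
In particular $\M_g$ has nonzero holomorphic forms of positive degree for all large $g$.}

\stmt{Corollary}{2.7} {\it For all but finitely many stable pairs $(g,n)$ with $g\geq1$, the stack $\M_{g,n}$ has a nonzero holomorphic form of positive degree, and ${\rm CH}_0(\M_{g,n})\otimes\Q$ is infinite-dimensional.}

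\pf Forms pull back injectively along the forgetful maps. By Corollary 2.6 it is therefore enough to find a form for each $g\geq1$ and some $n$. In genus one the discriminant cusp form gives one on $\M_{1,11}$ \cite{FP}. For $g\geq2$, write $K$ for canonical bundles. Forgetting the points one at a time, and using that the direct image of $\omega$ is $\E$, gives
$$H^0(\M_{g,n},K)=H^0(\M_g,K\otimes\E^{\otimes n}).$$
For $n=gk$ this contains $H^0(\M_g,K\otimes(\det\E)^k)$. The latter is nonzero for some $k$, since $\det\E$ is big.

If ${\rm CH}_0\otimes\Q$ were finite-dimensional, it would be supported on finitely many points. The decomposition of the diagonal of Bloch and Srinivas \cite{BS}, which holds with rational coefficients on $\M_{g,n}$ (cf.\ \cite{PS}), would then force all holomorphic forms of positive degree to vanish. \qed

\section{Further questions}

\subsection{} In which degrees do the forms on $\M_g$ lie? The sign in Theorem 2.5 is the one that forms of top degree would produce. But without a vanishing theorem we cannot conclude that the geometric genus of $\M_g$ is positive. It would also be interesting to write down even one of the forms.

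\subsection{} What is the least $g$ with $\chi(\M_g,\cO)\neq1$? The absolute value of our main term passes $1$ near $g=19$, a little below the range $g\geq22$ in which $\M_g$ is known to be of general type. Our error estimates say nothing about such small genera.

\subsection{} There are Gromov--Witten theories at every chromatic height \cite{AMS}. For Morava $E$-theory, single automorphisms should be replaced by commuting families of them. Is there a version of Proposition 2.4 for such families, and what does it say about $\M_g$?

\section*{Appendix I : Kontsevich--Witten correlators of large genus}

\subsection*{I.1} We prove Proposition 2.2 by deforming $\sigma$ to a case governed by the first Painlev\'e equation. With $\theta=\frac\pi3\sqrt s$, put
$$Y_1(s)=\frac{\cos\theta-\cos5\theta}{12\,\theta^2}=\frac{\sin2\theta\,\sin3\theta}{6\,\theta^2}=(1-s)\prod_j(1-s/s_j).$$
The $s_j$ are real and at least $9/4$, and $\sum1/s_j<\infty$. For $0\leq\lambda\leq1$ define
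$$Y(s)=(1-s)\prod_j(1-\lambda s/s_j)=\sum_{k\geq1}\eta_ks^{k-1},\qquad c_k=(2k-1)!!\,R^{2-2k}\eta_k .$$
These $c_k$ define correlators as in \S1.2. At $\lambda=1$, expanding the cosines gives $\sum c_kz^k=e^{-z/24}-e^{-25z/24}$, so we recover the correlators of \S2. {\it All constants and limits in this appendix are uniform in $\lambda$.}

Since $Y$ is entire, the $\eta_k$ and their $\lambda$-derivatives decay faster than geometrically. Write
$$\frac1{Y(s)}=\sum\alpha_js^j,\qquad\frac{1-s}{Y(s)}=\sum\beta_js^j,\qquad\beta=\sum\beta_j=-\frac1{Y'(1)},$$
with $\alpha_j=\beta_j=0$ for $j<0$. The numbers $\beta_j=\alpha_j-\alpha_{j-1}$ are nonnegative and $O(2^{-j})$. So $\alpha_j$ increases from $\alpha_0=1$ to $\beta$.

Put $[d_1,\dots,d_n]_g=\la\tau_{d_1}\cdots\tau_{d_n}\ra_g/\prod w_{d_i}$ and $V_{g,n}=[0,\dots,0]_g$. Brackets which are unstable or have a negative entry are zero. Let $J$ index all entries but the first. For stable $(g,n)$ other than $(0,3)$ and $(1,1)$, with $n\geq1$, the Virasoro equations say
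$$\sum_k\eta_k[d+k-1,d_J]_g=\frac1{R^2}\sum_{j\in J}(2d_j+1)[d+d_j-1,d_{J-j}]_g+\frac1{2R^4}\sum_{a+b=d-2}Q_{ab},$$
where
$$Q_{ab}=[a,b,d_J]_{g-1}+\sum_{g_1+g_2=g,\ J_1\sqcup J_2=J}[a,d_{J_1}]_{g_1}[b,d_{J_2}]_{g_2}.$$
Replace $d$ by $d+i$, multiply by $\alpha_i$, and sum over $i$. All sums are finite, and we get
\begin{equation}\label{rec}\begin{split}[d,d_J]_g={}&\frac1{R^2}\sum_{j\in J}\sum_{k\geq0}(2d_j+1)\,\alpha_{k+1-d_j-d}\,[k,d_{J-j}]_g\\&+\frac1{2R^4}\sum_{a,b\geq0}\alpha_{a+b+2-d}\,Q_{ab}.\end{split}\end{equation}
The initial values are $[0,0,0]_0=1$ and $[d]_1=\alpha_{1-d}/(8R^2)$. By induction all brackets with $n\geq1$ are nonnegative, and $V_{g,n}>0$. Because $\alpha_j$ is nondecreasing, the brackets are nonincreasing in each entry. In particular
\begin{equation}\label{mono}0\leq[d_1,\dots,d_n]_g\leq V_{g,n}.\end{equation}

\subsection*{I.2} Put $e_k=c_kw_k=R^2\eta_k/(2k+1)$ and $D=\sum e_k=R^2\int_0^1t^2Y(t^2)\,dt>0$. The dilaton equation is
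\begin{equation}\label{dil}\ell\,V_{g,n}=\sum_{k\geq1}e_k\,[k,0,\dots,0]_g .\end{equation}
Substitute (\ref{rec}) on the right. The result is the expression (\ref{rec}) for $V_{g,n+1}$, which involves only $\alpha_j$ with $j\geq1$, but with each $\alpha_j$ replaced by $\sum_ke_k\alpha_{j-k}$. This number is bounded above. It is the coefficient of $s^j$ in
$$R^2s\int_0^1t^2\,\frac{Y(t^2s)}{Y(s)}\,dt.$$
The quotient here is a product of series $(1-t^2us)/(1-us)$ with $u\geq0$. They have nonnegative coefficients, and one of them has $u=1$. So for $j\geq1$ the coefficient is at least $R^2\int_0^1t^2(1-t^2)\,dt>0$. Thus for all stable $(g,n)$,
\begin{equation}\label{addpt}V_{g,n+1}\asymp\ell\,V_{g,n}.\end{equation}

If $F$ is the full potential and $U=\partial_0^2F$, the KdV equation is $\partial_0\partial_1F=\frac12U^2+\frac1{12}\partial_0^2U$. In our notation,
\begin{equation}\label{kdv}4R^2[0,1]_g=V_{g-1,4}+6\sum_{i=1}^{g-1}V_{i,2}V_{g-i,2}.\end{equation}
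All terms in the $t_0$-derivatives of this equation are nonnegative. With (\ref{mono}) this gives, for any finite set $J$,
\begin{equation}\label{kdv2}V_{g-1,|J|+4}+6\sum_{g_1+g_2=g,\ J_1\sqcup J_2=J}V_{g_1,|J_1|+2}V_{g_2,|J_2|+2}\leq4R^2V_{g,|J|+2}.\end{equation}
Using (\ref{addpt}) for $n<2$, we obtain for all stable $(g,n)$ with $g\geq1$
\begin{equation}\label{handle}V_{g-1,n+2}\leq CV_{g,n}.\end{equation}

\subsection*{I.3} We claim that for fixed $n$ and $d_i$, as $g\to\infty$,
\begin{equation}\label{lim}[d_1,\dots,d_n]_g\sim V_{g,n},\qquad V_{g,n+1}\sim\ell\,V_{g,n}/D .\end{equation}
Subtracting two instances of (\ref{rec}) replaces the $\alpha_j$ by the geometrically decaying $\beta_j$. So
$$[d,d_J]_g-[d+1,d_J]_g=O\Bigl(V_{g,n-1}+V_{g-1,n+1}+\sum V_{g_1,|J_1|+1}V_{g_2,|J_2|+1}\Bigr).$$
The first two terms are $O(V_{g,n}/g)$ by (\ref{addpt}) and (\ref{handle}). In the sum, let $\ell_1,\ell_2$ be the sizes of the two factors, so that $\ell_1+\ell_2=\ell-1$, and fix a large $K$. By (\ref{addpt}), adding a point to both factors multiplies a term by at least $\ell_1\ell_2/C$. So by (\ref{kdv2}) the terms with $\ell_1,\ell_2>K$ sum to at most $CV_{g,n+1}/(K\ell)\leq CV_{g,n}/K$. There are boundedly many other terms, and each is $O(V_{g,n}/g^2)$ by (\ref{addpt}) and (\ref{handle}). As $K$ is arbitrary, the first claim follows. The second follows from it by dominated convergence in (\ref{dil}).

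Next we show that the sum in (\ref{kdv}) is $O(V_{g,2}/g^2)$. Put $A=2RD$ and $y_g=V_{g,2}A^{2g}/(2g)!$. By (\ref{lim}), equation (\ref{kdv}) becomes
\begin{equation}\label{yrec}y_g=(1+o(1))\,y_{g-1}+\Bigl(\frac3{2R^2}+o(1)\Bigr)\sum_{i=1}^{g-1}\binom{2g}{2i}^{-1}y_i\,y_{g-i}.\end{equation}
Hence $y_{g-1}\leq Cy_g$ and $y_g\geq e^{-o(g)}$. Since $|c_k|\leq C^kk!$, also $|\sigma_k|\leq C^kk!$, and Lemma 1.2 gives $y_g\leq C^g$. So the $i$th term of the sum is at most $(Ci/g)^{2i}y_g$. For a small fixed $\delta>0$, the terms with $\min(i,g-i)\leq\delta g$ therefore total $O(y_g/g^2)$.

In the other terms the binomial coefficient is at least $4^{\delta g}$. Let $\rho=\limsup_g(\sup_\lambda y_g)^{1/g}$, so that $1\leq\rho<\infty$. These terms total $O((2^{-\delta}\rho)^g)$, and (\ref{yrec}) gives
$$y_g\leq(1+o(1))\,y_{g-1}+O\bigl((2^{-\delta}\rho)^g\bigr).$$
This forces $\rho\leq\max(1,2^{-\delta}\rho)$, so $\rho=1$. Then $2^{-\delta g}=o(y_g/g^2)$, and the assertion is proved. Together with (\ref{addpt}), (\ref{kdv}) and (\ref{lim}) it gives
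\begin{equation}\label{lim2}V_{g-1,2}\sim4R^2V_{g,0},\qquad\sum_{i=1}^{g-1}V_{i,1}V_{g-i,1}=O(V_{g,0}/g).\end{equation}

\subsection*{I.4} We can now follow $V_{g,0}$ as $\lambda$ varies. Take $J$ empty in (\ref{rec}). By (\ref{mono}), (\ref{lim}) and (\ref{lim2}), the ratios $Q_{ab}/V_{g,0}$ are uniformly bounded, and each tends to $4R^2$. Therefore $([0]_g-[k]_g)/V_{g,0}$ is $O(k^2)$ and tends to $2p_k/R^2$, where for $k\geq1$
$$p_k=\sum_{j\geq2}(j-1)(\alpha_j-\alpha_{j-k})=1+\sum_{i\geq0}\beta_i\Bigl(k(i-1)+\binom k2\Bigr).$$
This is a quadratic polynomial in $k$ with leading coefficient $\beta/2$. So $p_k=(2k+1)(\beta k/4+q)+q'$ with $q,q'$ independent of $k$.

Let a dot denote $d/d\lambda$. Since $t_k=-c_k$, we have $\dot V_{g,0}=-\sum\dot e_k[k]_g$. Combining this with (\ref{dil}),
$$\frac{\dot V_{g,0}}{V_{g,0}}=-(2g-2)\frac{\dot D}D+\sum_k\Bigl(\dot e_k-\frac{\dot D}De_k\Bigr)\frac{[0]_g-[k]_g}{V_{g,0}}.$$
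The limit of the sum is found from the identities
$$\sum e_k=D,\qquad\sum(2k+1)e_k=R^2Y(1)=0,\qquad\sum k(2k+1)e_k=-R^2/\beta$$
and their $\lambda$-derivatives. The terms in $q$ and $q'$ drop out, and we obtain
$$\frac{\dot V_{g,0}}{V_{g,0}}=-\Bigl(2g-\frac52\Bigr)\frac{\dot D}D+\frac{\dot\beta}{2\beta}+o(1).$$
So the values of $V_{g,0}A^{2g-5/2}\beta^{-1/2}$ at $\lambda=1$ and at $\lambda=0$ have ratio tending to $1$.

At $\lambda=0$ the only nonzero time is $t_2=3/R^2$, and $\beta=1$, $A=4R^3/15$. Letting $t_0$ vary, the string and KdV equations give $U=t_0+t_2(\frac12U^2+\frac1{12}\partial_0^2U)$. Substituting $U=(1-u)/t_2$ and $z=1-2t_2t_0$ shows that $V_{g,2}=-u_g(4t_2^3)^g/t_2$ for $g\geq1$. Here $\sum u_gz^{(1-5g)/2}$, with $u_0=1$, is the formal solution of the Painlev\'e equation $u^2-\frac16u''=z$. It is known \cite{Kap,GLM} that
$$-u_g\sim\frac{3^{1/4}}{2\pi^{3/2}}\Bigl(\frac{8\sqrt3}5\Bigr)^{1/2-2g}\,\Gamma\Bigl(2g-\frac12\Bigr).$$
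Thus $V_{g,2}\sim(R/2\pi^3)^{1/2}\,\Gamma(2g-\frac12)A^{1/2-2g}$ at $\lambda=0$. By (\ref{lim}) and the preceding paragraph, at $\lambda=1$ and for fixed $n$,
\begin{equation}\label{vol}V_{g,n}\sim(2R)^{n-2}\Bigl(\frac{R\beta}{2\pi^3}\Bigr)^{1/2}\,\Gamma\Bigl(\ell-\frac12\Bigr)A^{1/2-\ell}.\end{equation}

The formula for $Y_1$ gives $D=9\sqrt3/(5\pi)$ and $\beta=8\pi/(3\sqrt3)$. So $A=36/5$, and (\ref{vol}) reads $V_{g,n}\sim(2\pi)^{-5/2}(2R)^nf(\ell)$. With (\ref{lim}) this is the second part of Proposition 2.2. For the first part, (\ref{mono}) and repeated use of (\ref{handle}) reduce us to bounding $V_{g,0}$ and $V_{g,1}$, and (\ref{vol}) does this. \qed\medskip

[As a check on (\ref{vol}), the same argument applies to Weil--Petersson volumes, with $R=1/2$ and $Y_1=\sin(\pi\sqrt s)/(\pi\sqrt s)$. It yields the formula of \cite{MZ}, with the constant $1/\sqrt\pi$ predicted by Zograf.]

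\section*{Appendix II : the moving sectors}

\subsection*{II.1} We prove Proposition 2.4; constants now depend only on $\Lambda$. Let $(X,h)$ be a general point of a moving component, and let $v=1,\dots,N$ index the $h$-orbits of irreducible components of $X$. Let $X_v$ be the normalization of one member of the orbit $v$. Its {\it special} points are those lying over nodes or marked points. We attach to $v$ the following numbers:
\begin{itemize}
\item the length $r_v$ of the orbit, the order $m_v$ of $h^{r_v}$ on $X_v$, and $M_v=r_vm_v\geq2$;
\item the total size $\ell_v$ of the orbit, so that $\sum\ell_v=\ell$;
\item the genus $\gamma_v$ of $X_v/h^{r_v}$;
\item the number $b_v$ of {\it distinguished} points on this quotient, namely the $s_v$ images of special points together with all other branch points.
\end{itemize}
By the Riemann--Hurwitz formula,
$$\ell_v/M_v=2\gamma_v-2+s_v+\sum(1-1/m),$$
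the sum running over the ramification indices $m$ at the other branch points. A positive number of this form is at least $1/42$. Hence
\begin{equation}\label{rh}2\gamma_v-2+s_v\leq\ell_v/2,\qquad M_v(\gamma_v+b_v)\leq C\ell_v .\end{equation}
In particular any factor $(CM_v)^{C(\gamma_v+b_v)}$ or $C^{M_v(\gamma_v+b_v)}$ is at most $C^{\ell_v}$. Also there are at most $C^\ell$ ordered lists of these numbers.

Fix such a list. Let $H_v$ be the stack of admissible $\Z/m_v$-covers of stable curves of type $(\gamma_v,b_v)$, in the smooth form constructed in \cite{ACV}. It is proper, its boundary has normal crossings, and it is flat over $\M_{\gamma_v,b_v}$ of degree at most $m_v^{2\gamma_v+b_v}$. The classes $\kappa$ and $\psi$ on $H_v$ will be those pulled back from $\M_{\gamma_v,b_v}$.

A general point of $\prod H_v$ determines the normalization of $X$ with its automorphism, by taking $r_v$ copies of each $X_v$. Put $s=\sum s_v$. To recover $(X,h)$ we must choose which $s$ distinguished points give special orbits, which of these are the $n$ marked points, an involution of the other $s-n$ orbits, and an equivariant identification of each with its partner. By (\ref{fact}) and (\ref{rh}) the number of choices is at most
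\begin{equation}\label{glue}C^\ell\,\ell^{\,n+(s-n)/2}.\end{equation}
The choices form a finite \'etale cover of $\prod H_v$. We keep those of its components which produce general points of moving components. By stabilizing and glueing, they map to $I\M_{g,n}$. When all lists are taken together, the degree over a moving component is $N!\prod r_v\,b_v!$. This counts the orderings of the orbits, the choices of the $X_v$, and the orderings of the distinguished points. Since $X$ is connected,
\begin{equation}\label{conn}(s-n)/2\geq N-1 .\end{equation}

\subsection*{II.2} On this cover, $\Omega$ is in equivariant $K$-theory a sum of induced bundles. There is one for each $v$, induced from the cotangent bundle $\Omega_v$ of the moduli space of $X_v$ with its special points. There is one for each orbit of nodes of $X$, induced from $L\otimes L'$. For an orbit of length $r$, a Chern root $x$ on which $h^r$ acts by $\zeta$ contributes to $\cK(\Omega)$ the factor
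\begin{equation}\label{ind}\frac x{e^{rx}-1}\quad\text{if }\zeta=1,\qquad\frac1{1-\zeta e^{rx}}\quad\text{if }\zeta\neq1.\end{equation}

For an orbit of nodes $\zeta\neq1$, as otherwise the orbit could be smoothed equivariantly. Suppose first that it joins two different orbits of special points, at $v$ and $v'$ (possibly equal), with ramification indices $m$ and $m'$. Then
$$r=M_v/m=M_{v'}/m',\qquad\zeta^{mm'}=1,\qquad x=\psi/m+\psi'/m'.$$
If $|\psi|\leq1/(2M_{v'})$ and $|\psi'|\leq1/(2M_v)$, then $|rx|\leq1/(mm')$. By (\ref{root}), the coefficient of $\psi^a\psi'^b$ in (\ref{ind}) is bounded by
$$M_vM_{v'}(2M_{v'})^a(2M_v)^b\leq e^{3(M_v+M_{v'})}\,a!\,b!\,.$$
If instead an orbit of special points is glued to itself, then $r=M_v/(2m)$, $\zeta^{2m}=1$ and $x=2\psi/m$. The same reasoning bounds the coefficient of $\psi^a$ by $e^{3M_v}a!$.

By (\ref{rh}) the product of all these exponentials is at most $C^\ell$. So is $\prod\Lambda^{m_i}$, since $m_i=M_v$ for a marked point on $X_v$. At such a point $m_i\psi_i$ is the $\psi$-class of the quotient curve. It remains to bound the factor $\cK_v$ which (\ref{ind}) assigns to $\Omega_v$.

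\stmt{Lemma}{II.2} {\it Fix which distinguished points are special. Then, summing over the components $H$ of $H_v$ that occur,}
$$\sum_H\ \sum_{k_1,\dots,k_{b_v}\geq0}\Bigl|\int_H\cK_v\prod\psi_i^{k_i}\Bigr|\prod k_i!\,\Lambda^{k_i}\leq C^{\ell_v}(2\gamma_v-2+b_v)!\,.$$

\pf Drop the subscript $v$ from $r,m,M,\gamma,b$. Let $\Omega_\zeta$ be an eigenbundle of $\Omega_v$. We claim that its rank is at most $3\gamma+2b$, and that for $k\geq1$
\begin{equation}\label{shape}\ch_k\Omega_\zeta=a\,\kappa_k+\sum_ia_i\psi_i^k+\nu_*\sum_{i+j=k-1}a_{ij}\psi^i\psi'^j .\end{equation}
Here the coefficients are locally constant on $H$ or $H^{(1)}$, and bounded by $C^km$.

To see this, use the residue sequence as in \S2.1. It stays exact on $H$, because the general curve is smooth. The only components of a cover which stabilization contracts are rational bridges. Each is a double cover of a tail carrying just two branch points, and no two are adjacent. Contracting them does not change $\Omega^{\log}$.

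An eigenbundle of $\Omega^{\log}$ is thus the direct image, from the quotient curve, of an $m$th root of $\omega_{\log}^{2m}(-\sum m\epsilon_ip_i)$ with $0\leq\epsilon_i\leq2$, and there is no higher direct image. Its rank is $3\gamma-3+2b-\sum\epsilon_i$. Chiodo's formula \cite{Chi} expresses its Chern character in the form (\ref{shape}). The coefficients are numbers $\pm B_{k+1}(\epsilon)/(k+1)!$ with $0\leq\epsilon\leq2$, multiplied in the boundary term by the order $m'\leq m$ of the stabilizer of the node.

Near a boundary branch $t=0$ of $H$, the corresponding nodes of the stable model form one orbit. Their smoothing parameter is $t^e$ up to a unit, where $e=2$ for a contracted bridge and $e=1$ otherwise. So this branch contributes to an eigensheaf of $\Omega^{\log}/\Omega$ either zero, or $\cO/(t^e)$ twisted by a line bundle of finite order. The Chern character of the latter is $\nu_*((1-e^{-ex})/x)$, with $x=-(\psi+\psi')/m'$. This proves the claim.

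Since $|1-e^{2\pi ij/m}|\geq4j/m$ for $0<j\leq m/2$, we have $\prod_{\zeta\neq1}\max(1,|1-\zeta|^{-1})\leq e^{2m}$. So the constant term of $\cK_v$ is at most $C^{m(\gamma+b)}$ in absolute value. Divide each factor (\ref{ind}) by its constant term. By (\ref{root}) its logarithm is then bounded on $|x|\leq1/M$. Thus $\cK_v$ is its constant term times
$$\exp\sum_{\zeta,\,k\geq1}u_{\zeta,k}\,\ch_k\Omega_\zeta,\qquad|u_{\zeta,k}|\leq CM^kk!\,.$$
The exponent has the form (\ref{shape}) in degree $k$, with coefficients bounded by $k!\,T^k$ for $T=CM^3$.

Expand the exponential by (\ref{expo}). Let $F_T(z)=\sum_{k\geq1}k!\,T^kz^k$. Then $e^{F_T}-1$ is majorized by $F_{2T}$, so each edge factor is majorized by $F_{2T}(z)/z$ at $z=\psi+\psi'$. After enlarging the constant in $T$, it is majorized by $T(1+F_T(\psi))(1+F_T(\psi'))$. Likewise the factor at each leg, including the weights $k_i!\,\Lambda^{k_i}$, is majorized by $1+F_T(\psi_i)$.

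By flatness, the spaces $H^{(j)}$ have total degree at most $m^{2\gamma+b}$ over each component of $\M_{\gamma,b}^{(j)}$. Monomials in $\kappa$ and $\psi$ have nonnegative integrals, so we may replace every series by its majorant. Lemma 1.2 and (\ref{crude}) now bound the sum in the statement by
$$C^{m(\gamma+b)}\,m^{2\gamma+b}\,(CT)^{C(\gamma+b)}\,(2\gamma-2+b)!\,.$$
The lemma follows from (\ref{rh}). \qed

\subsection*{II.3} Combine the lemma with (\ref{glue}), and divide by the degree found in II.1. The contribution of one list to $W_{g,n}(\Lambda)$ is at most
$$\frac{C^\ell\,\ell^{(s+n)/2}}{N!}\prod_v\frac{(2\gamma_v-2+b_v)!}{b_v!}.$$
We have $(2\gamma_v-2+b_v)!/b_v!\leq C^{\ell_v}\ell^{2\gamma_v}$ and $1/N!\leq C^\ell\ell^{-N}$. So this is at most $C^\ell$ times $\ell$ to the power
$$\frac{s+n}2-N+2\sum\gamma_v=\sum_v(2\gamma_v-2+s_v)+N-\frac{s-n}2\leq\frac\ell2+1,$$
by (\ref{rh}) and (\ref{conn}). Summing over the at most $C^\ell$ lists proves Proposition 2.4. \qed

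\end{document}
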